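\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pe}{\mathsf{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}

\title{Hardness of Coloring 3-Colorable 3-Uniform Hypergraphs\\
using Products of the Low Degree Long Code}
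\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The low degree long code has led to super-polylogarithmic hardness of
coloring for hypergraphs of uniformity four and above. We show that it
does so for 3-colorable 3-uniform hypergraphs as well. The proof combines
the square noise used by Dinur, Harsha, Srinivasan and Varma
[{\em STACS}, 2015] to derandomize $K_3^{\otimes R}$ with the arithmetic
removal lemma of Fox and Lov\'asz [{\em Adv.\ Math.}, 2017].

Our first result concerns quadratic polynomials over $\F_3$. If three
sets of them contain an $\epsilon$ fraction of the solutions to
$f+g+h=0$, then they contain an $\epsilon^{O(1)}$ fraction of the
solutions to $f+g+h=-p^2$, where $p$ ranges over polynomials of degree one.

Our second and main result is that, for some constant $c>0$, it is
quasi-NP-hard to color a 3-colorable 3-uniform hypergraph on $N$ vertices
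with $2^{(\log N)^c}$ colors, or even to find an independent set of
fractional size $2^{-(\log N)^c}$ in it. The best bound in the literature
was $O((\log N)^{1/4})$ colors. The reduction starts from ordinary Label
Cover and does not use a multilayered PCP.
\end{abstract}

\section{Introduction}

Barak et al.~\cite{BGHMRS} discovered that the long code can often be
replaced by its restriction to polynomials of low degree. Dinur, Harsha,
Srinivasan and Varma~\cite{DHSV} carried this idea over to graph products.
They showed that $K_3^{\otimes R}$ shares much of its independent set
structure with a far smaller subgraph, whose vertices are low degree
polynomials over $\F_3$ and in which $f$ is adjacent to $f\pm(p^2+1)$.
The noise $p^2+1$, which originates in the work of Guruswami et
al.~\cite{GHHSV}, has two useful features. It never vanishes, so
evaluation at a point is a proper 3-coloring. Also, a random square is
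almost unbiased against every character that cannot be decoded to a short
list of points.

The application to graph coloring in~\cite{DHSV} depends on a
quantitative form of the Unique Games Conjecture. Here we use the same
idea, in degree two, for a problem about hypergraphs, and we need no such
conjecture. We prove two results. (1) Square noise can be inserted into
the arithmetic removal lemma without losing its polynomial bounds
(Theorem~\ref{thm:squares}). (2) Coloring a 3-colorable 3-uniform
hypergraph with $2^{(\log N)^{\Omega(1)}}$ colors is quasi-NP-hard
(Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

\subsection{Triangle removal with square noise}

Let $W$ be a finite dimensional vector space over $\F_3$. A
\emph{triangle} is an ordered triple $(x,y,z)\in W^3$ with $x+y+z=0$.
There are $|W|^2$ triangles, including the constant ones $(x,x,x)$.
Building on the solution of the cap set problem~\cite{CLP,EG}, Fox and
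Lov\'asz proved the following. Their exponent is about $13.901$, which we
round up.

\begin{theorem}[{\cite[Theorem 1]{FL}}]\label{thm:fl}
Let $0<\epsilon<1$ and $X,Y,Z\subseteq W$. If $X\times Y\times Z$ contains
fewer than $(\epsilon/3)^{14}|W|^2$ triangles, then there is a set
$D\subseteq W$ with $|D|\le\epsilon|W|$ such that every triangle in
$X\times Y\times Z$ has an entry in $D$.
\end{theorem}

Our first result deduces a statement in which the right hand side of the
equation is perturbed by a random square.

\begin{theorem}\label{thm:squares}
Let $L$ and $Q$ be linear spaces of $\F_3$-valued functions on a finite
set, such that $p^2\in Q$ for every $p\in L$. Let $X,Y,Z\subseteq Q$. If
$$\Pr_{x,y\in Q}\,[\,x\in X,\ y\in Y,\ -x-y\in Z\,]\ \ge\ \epsilon,$$
then
$$\Pr_{x,y\in Q,\ p\in L}\,[\,x\in X,\ y\in Y,\ -x-y-p^2\in Z\,]\ \ge\
(\epsilon/12)^{14}.$$
\end{theorem}

The squares may be an exponentially small fraction of $Q$, but the bound
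does not depend on the dimensions. The proof rests on an identity in
characteristic three: if $a+b+c=0$, then $a^2+b^2+c^2=-(a-b)^2$. A related
use of the polynomial method is Green's theorem on square differences in
function fields~\cite{Green}, where the source and the target of the
squaring map have comparable dimensions.

\subsection{Hardness for 3-uniform hypergraphs}

A set of vertices in a hypergraph is \emph{independent} if it contains no
hyperedge. A hypergraph is \emph{$q$-colorable} if its vertices can be
partitioned into $q$ independent sets. A problem is \emph{quasi-NP-hard}
if a polynomial time algorithm for it would put NP inside
$\mathrm{DTIME}(2^{\poly(\log n)})$.

Khot~\cite{Khot} proved that coloring a 3-colorable 3-uniform hypergraph
on $N$ vertices with $(\log\log N)^{\Omega(1)}$ colors is quasi-NP-hard.
Dinur, Regev and Smyth~\cite{DRS} obtained such a bound even for
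2-colorable hypergraphs. Using the low degree long code and square noise,
Guruswami et al.~\cite{GHHSV} raised the bound in the 3-colorable case to
$(\log N)^{\Omega(1/\log\log\log N)}$. The best bound in the literature is
very recent, and holds already in the 2-colorable case.

\begin{theorem}[Bhangale, KM and Rubin-Toles~\cite{BKR}]\label{thm:bkr}
It is quasi-NP-hard to color a 2-colorable 3-uniform hypergraph on $N$
vertices with $O((\log N)^{1/8})$ colors. Under randomized reductions, the
same holds with $O((\log N)^{1/4})$ colors.
\end{theorem}

Much more is known for larger uniformity. Khot and Saket~\cite{KS} reached
$2^{(\log N)^{\Omega(1)}}$ colors for 2-colorable 12-uniform hypergraphs.
Varma~\cite{Varma} extended this to the 2-colorable 8-uniform and
4-colorable 4-uniform cases, and Huang~\cite{Huang} obtained the exponent
$1/10-o(1)$ in the 8-uniform case. For 3-colorable graphs, recent
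preprints~\cite{FMW,OpenAI} give NP-hardness for every constant number of
colors. Our second result brings 3-uniform hypergraphs into the range of
Khot and Saket.

\begin{theorem}\label{thm:main}
There is a deterministic reduction that takes a 3SAT formula of size $n$
and an integer $s\ge2$, and outputs in time $\poly(n,N)$ a 3-uniform
hypergraph $\Hy$ on $N\le n^{O(s^2\log s)}\cdot 2^{s^{O(1)}}$ vertices
such that
\begin{itemize}
\item if the formula is satisfiable, then $\Hy$ is 3-colorable;
\item if it is unsatisfiable, then every independent set in $\Hy$ has
fewer than $2^{-s}N$ vertices.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
There is a constant $c>0$ such that the following holds for all fixed
$q\ge3$ and $\kappa\ge3$. Given a $q$-colorable $\kappa$-uniform
hypergraph on $N$ vertices:
\begin{enumerate}
\item It is quasi-NP-hard to find an independent set of fractional size
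$2^{-(\log N)^c}$, and hence to find a coloring with $2^{(\log N)^c}$
colors.
\item For any constant $C\ge 1$, no polynomial time algorithm finds a
coloring with $(\log N)^C$ colors unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(n^{(\log\log n)^3})$.
\end{enumerate}
\end{corollary}

The constant $c$ depends on the constants in the PCP and parallel
repetition theorems, and we have not tried to optimize it. Our argument
does not apply to graphs or to 2-colorable 3-uniform hypergraphs.

\subsubsection{Products in place of layers}

A natural 3-query test on Label Cover makes two queries on one side and one
on the other, so the resulting hypergraph can be colored by sides. The
reductions in~\cite{Khot,DRS,GHHSV,BKR} get around this with a
multilayered PCP~\cite{DGKR}. Coloring by layers is then still proper, and
the instance size is exponential in the number of layers. These reductions
therefore cannot go beyond $O(\log N)$ colors, however short the inner
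code is.

We take a product instead. A vertex is a tuple of $t=O(s)$ quadratic
polynomials, each of which may live on either side of the Label Cover
instance. Its intended color is the sum of their values. In every position
of a hyperedge, the three entries are either equal or form a query to a
linear consistency test. In both cases their values add up to zero. In one
position the test also carries the noise $-(p^2+1)$, and this keeps the
hyperedge from being monochromatic.

Choosing one consistency test for each position embeds a copy of $\F_3^t$
in the vertex set. By the cap set theorem, a set of density $2^{-s}$
contains many triangles of these copies. This plays the role that the
pigeonhole principle over layers plays in earlier work, but its cost is
polynomial in $s$ rather than in $2^s$. We are left with a single position
in which many noiseless tests lie inside our set.
Theorem~\ref{thm:squares} then produces many tests with noise $-p^2$. If
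there are none with noise $-(p^2+1)$, the difference must come from
characters that are nontrivial on the constant functions, and these can be
decoded.

Several ingredients come from earlier work. The noisy test in one position
is modeled on that of~\cite{GHHSV}. Analyzing the degree two code through
the rank of a bilinear form is due to Khot and Saket~\cite{KS}. Leaving
some coordinates of a repeated game unprojected goes back to Feige and
Kilian~\cite{FK} and to smooth Label Cover~\cite{Khot}. Adding up queries
to independent instances resembles Chan's direct sum of PCPs~\cite{Chan}.

\section{Preliminaries}

All logarithms are to base 2. Unless stated otherwise, random choices are
uniform and independent.

\subsection{Low degree polynomials}

Let $\Omega=\Sigma_1\times\dots\times\Sigma_k$, where $k\ge2$ and
$|\Sigma_i|\le R$ for all $i$. For $d\in\{1,2\}$, let $\Pe_d(\Omega)$ be
the $\F_3$-span of the functions $\Omega\to\F_3$ that depend on at most
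$d$ coordinates. Equivalently, it consists of the polynomials of degree at
most $d$ in the indicator variables $\one[x_i=\sigma]$. The degree two
long code of $x\in\Omega$ is the table of values $f(x)$ for
$f\in\Pe_2(\Omega)$.

Both spaces contain the constant function $1$. The product of two elements
of $\Pe_1(\Omega)$ lies in $\Pe_2(\Omega)$, and
$\dim\Pe_2(\Omega)\le k^2R^2$.

A \emph{projection} from $\Omega$ to
$\Omega'=\Sigma'_1\times\dots\times\Sigma'_k$ is a map
$\pi(x)=(\pi_1(x_1),\dots,\pi_k(x_k))$. If $h\in\Pe_2(\Omega')$, then
$h\circ\pi\in\Pe_2(\Omega)$.

\subsection{Fourier analysis on quadratic polynomials}

Let $\omega=e^{2\pi i/3}$. The characters of $\Pe_2(\Omega)$ are the
functions $\chi_\alpha(f)=\omega^{\alpha(f)}$, where
$\alpha:\Pe_2(\Omega)\to\F_3$ is a linear functional. We identify a set
$A\subseteq\Pe_2(\Omega)$ with its indicator function and write
$A=\sum_\alpha\widehat A(\alpha)\chi_\alpha$. By Parseval's identity,
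\begin{equation}\label{eq:parseval}
\sum_\alpha|\widehat A(\alpha)|^2=\E_f A(f)\le1 .
\end{equation}

\begin{definition}[Marginals and rank]
Let $\alpha$ be a linear functional on $\Pe_2(\Omega)$. Its $i$th
\emph{marginal} is the function $\alpha_i:\Sigma_i\to\F_3$ given by
$\alpha_i(\sigma)=\alpha(\one[x_i=\sigma])$. Its \emph{rank} is the rank
of the symmetric bilinear form $(p,p')\mapsto\alpha(pp')$ on
$\Pe_1(\Omega)$. For a projection $\pi:\Omega\to\Omega'$, the functional
$\pi\alpha$ on $\Pe_2(\Omega')$ is defined by
$(\pi\alpha)(h)=\alpha(h\circ\pi)$.
\end{definition}

By linearity,
\begin{equation}\label{eq:marginals}
\sum_{\sigma\in\Sigma_i}\alpha_i(\sigma)=\alpha(1)=(\pi\alpha)(1)
\qquad\text{and}\qquad
(\pi\alpha)_i(\sigma')=\sum_{\sigma\in\pi_i^{-1}(\sigma')}\alpha_i(\sigma).
\end{equation}
The next lemma is the degree two counterpart of the bound on random
squares in~\cite{GHHSV,DHSV}.

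\begin{lemma}\label{lem:gauss}
For every linear functional $\alpha$ on $\Pe_2(\Omega)$,
\begin{enumerate}
\item $\left|\E_{p\in\Pe_1(\Omega)}\chi_\alpha(p^2)\right|
=3^{-\rank(\alpha)/2}$;
\item $\rank(\alpha)\ge|\supp\alpha_i|$ for every $i\in[k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The square of the left side of the first item is
$$\E_{p,p'}\omega^{\alpha((p+p')^2-p^2)}
=\E_{p'}\Big[\omega^{\alpha(p'^2)}\,\E_p\omega^{2\alpha(pp')}\Big].$$
The inner expectation vanishes unless $p'$ is in the radical of the
bilinear form. In that case it equals $1$, and $\alpha(p'^2)=0$. The
radical has density $3^{-\rank(\alpha)}$ in $\Pe_1(\Omega)$, which proves
the first item.

For the second, consider the functions $\one[x_i=\sigma]$ for
$\sigma\in\Sigma_i$. They are idempotent and have disjoint supports, so
the matrix of the form on them is diagonal with entries
$\alpha_i(\sigma)$.
\end{proof}

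\subsection{Label Cover}

\begin{definition}[Label Cover]
An instance $G=(U,V,E,\Sigma_U,\Sigma_V,\{\pi_e\}_{e\in E})$ is a
bipartite multigraph $(U,V,E)$ with a map $\pi_e:\Sigma_V\to\Sigma_U$ on
each edge. A labeling $\sigma$ assigns elements of $\Sigma_U$ to $U$ and
elements of $\Sigma_V$ to $V$. It satisfies $e=(u,v)$ if
$\pi_e(\sigma(v))=\sigma(u)$. The largest fraction of edges satisfied by a
labeling is $\val(G)$. The instance $G^m$ has sides $U^m$ and $V^m$, edge
set $E^m$, label sets $\Sigma_U^m$ and $\Sigma_V^m$, and maps applied
coordinatewise.
\end{definition}

Apart from Theorem~\ref{thm:fl}, the only result we use without proof is
the following standard consequence of the PCP theorem and parallel
repetition.

\begin{theorem}[\cite{AS,ALMSS,Raz}]\label{thm:raz}
There are constants $R_0\ge2$ and $0<\gamma\le1$, and a polynomial time
reduction from 3SAT to Label Cover instances $G_0$ with label sets of size
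at most $R_0$, such that
\begin{itemize}
\item YES case: if the formula is satisfiable, then $\val(G_0)=1$;
\item NO case: otherwise, $\val(G_0^m)\le2^{-\gamma m}$ for every $m\ge1$.
\end{itemize}
\end{theorem}

\section{Triangle Removal with Square Noise}

Throughout, let $\varphi(\epsilon)=(\epsilon/12)^{14}$. This function is
increasing and convex on $[0,1]$. We will use Theorem~\ref{thm:fl} twice,
both times in the following form.

\begin{lemma}\label{lem:coupling}
Let $W$ be a finite dimensional vector space over $\F_3$. Let $(x,y,z)$ be
a random triangle, drawn from any distribution under which each of $x,y,z$
is uniform in $W$. If $(x,y,z)\in X\times Y\times Z$ with probability at
least $\epsilon$, then $X\times Y\times Z$ contains at least a
$\varphi(\epsilon)$ fraction of all triangles.
\end{lemma}

\begin{proof}
We may assume $\epsilon>0$. If the conclusion fails, then
Theorem~\ref{thm:fl} with parameter $\epsilon/4$ gives a set $D$ of
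density at most $\epsilon/4$ that meets every triangle in
$X\times Y\times Z$. But the random triangle meets $D$ with probability at
most $3\epsilon/4<\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:squares}}

Let $W=Q\times L$, and lift $X$ to
$$X'=\{(F,a)\in W: F+a^2\in X\}.$$
Define $Y'$ and $Z'$ in the same way.

Choose a uniformly random triangle $(x,y,z)$ in $Q$ and an independent
$a\in L$. Since $3a=0$ and $3a^2=0$, the triple
$$\big((x-a^2,a),\ (y-a^2,a),\ (z-a^2,a)\big)$$
is a triangle in $W$. Each of its entries is uniform in $W$. It lies in
$X'\times Y'\times Z'$ exactly when $(x,y,z)\in X\times Y\times Z$, which
has probability at least $\epsilon$. By Lemma~\ref{lem:coupling}, a
uniformly random triangle $\big((F_1,a),(F_2,b),(F_3,c)\big)$ in $W$ lies
in $X'\times Y'\times Z'$ with probability at least $\varphi(\epsilon)$.

For this uniformly random triangle, put
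$$x=F_1+a^2,\qquad y=F_2+b^2,\qquad z=F_3+c^2,\qquad p=a-b.$$
As $F_1,F_2,a,b$ are independent and uniform, so are $x,y\in Q$ and
$p\in L$. Using $F_1+F_2+F_3=0$ and $c=-a-b$, we get
$$x+y+z=a^2+b^2+(a+b)^2=2a^2+2ab+2b^2=-(a-b)^2=-p^2 .$$
Finally, the triangle lies in $X'\times Y'\times Z'$ if and only if
$x\in X$, $y\in Y$ and $z=-x-y-p^2\in Z$. \qed

\section{Hardness of Hypergraph Coloring}

This section proves Theorem~\ref{thm:main}. We first describe a single
position of the product. It depends on an integer $\ell\ge1$ and an even
integer $k\ge2$.

Let $G_0$ be the instance given by Theorem~\ref{thm:raz}, and let
$G=G_0^\ell=(U,V,E,\Sigma_U,\Sigma_V,\{\pi_e\})$. Its label sets have size
at most $R=R_0^\ell$. A \emph{type} is a tuple $\tau\in(U\cup V)^k$. Let
$\Omega_\tau$ be the product of the label sets of $\tau_1,\dots,\tau_k$,
and write $L_\tau=\Pe_1(\Omega_\tau)$ and $Q_\tau=\Pe_2(\Omega_\tau)$.

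\begin{definition}[Queries]
A \emph{query} $\theta=(e_1,\dots,e_k,S)$ consists of edges
$e_i=(u_i,v_i)\in E$ and a set $S\subseteq[k]$ of size $k/2$. It
determines
\begin{itemize}
\item the type $\bv=(v_1,\dots,v_k)$;
\item the type $\bu$, whose $i$th entry is $v_i$ if $i\in S$ and $u_i$
otherwise;
\item the projection $\pi:\Omega_\bv\to\Omega_\bu$, which is the identity
in the coordinates $i\in S$ and is $\pi_{e_i}$ in the others.
\end{itemize}
\end{definition}

We suppress the dependence of $\bu$, $\bv$ and $\pi$ on $\theta$.

\begin{definition}[Points and lines]
A \emph{point} is a triple $(b,\tau,f)$, where $b\in\F_3$, $\tau$ is a
type and $f\in Q_\tau$. We call $b$ its \emph{role}, and write $\X$ for
the set of points. A \emph{line} $\lambda$ over a query $\theta$ consists
of three points
$$\lambda(0)=(0,\bu,h),\qquad\lambda(1)=(1,\bv,f),\qquad
\lambda(2)=(2,\bv,g).$$
The line is \emph{flat} if $h\circ\pi+f+g=0$. It is \emph{noisy} if
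$h\circ\pi+f+g=-(p^2+1)\circ\pi$ for some $p\in L_\bu$. A \emph{random
flat line} is obtained by choosing $\theta$, then $h\in Q_\bu$ and
$f\in Q_\bv$, and setting $g=-f-h\circ\pi$.
\end{definition}

The soundness of the reduction rests on the next lemma, which we prove in
Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
For every $0<\epsilon\le1/4$ there are $\ell=O(\log\log1/\epsilon)$ and an
even $k=O(\log1/\epsilon)$ for which the following holds in the NO case.
If a set $K\subseteq\X$ contains a random flat line with probability at
least $\epsilon$, then $K$ contains a noisy line.
\end{lemma}

\paragraph{The reduction.}
Given $s$, let
$$\delta=2^{-s},\qquad\epsilon=\varphi(\delta)/2,\qquad
t=\lceil\log_3(1/\epsilon)\rceil,$$
and take $k$ and $\ell$ from Lemma~\ref{lem:key}. Let $\mu$ be the
distribution of the point $\lambda(b)$, where $\lambda$ is a random flat
line and $b\in\F_3$ is uniform.

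We define a weighted hypergraph $\Hy_0$. Its vertex set is $\X^t$, with
the product weights $\mu^t$. The set $\{a,a',a''\}$ is a hyperedge if
there is a position $j\in[t]$ such that
\begin{itemize}
\item $\{a_j,a'_j,a''_j\}$ is a noisy line, and
\item for every $i\ne j$, either $a_i=a'_i=a''_i$ or $\{a_i,a'_i,a''_i\}$
is a flat line.
\end{itemize}
The three points of a line have different roles, so every hyperedge has
exactly three vertices.

\begin{lemma}[Completeness]\label{lem:completeness}
In the YES case, $\Hy_0$ is 3-colorable.
\end{lemma}

\begin{proof}
Let $\sigma$ satisfy all edges of $G$, and write
$\sigma(\tau)=(\sigma(\tau_1),\dots,\sigma(\tau_k))\in\Omega_\tau$. Then
$\pi(\sigma(\bv))=\sigma(\bu)$ for every query. Give the point
$(b,\tau,f)$ the value $f(\sigma(\tau))\in\F_3$, and color each vertex by
the sum of the values of its $t$ points.

The values of three equal points add up to zero, and so do the values on a
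flat line. The values on a noisy line add up to $-(p(\sigma(\bu))^2+1)$,
which is nonzero because $-1$ is not a square in $\F_3$. So the three
colors in a hyperedge have a nonzero sum, and they cannot all be equal.
\end{proof}

\begin{lemma}[Soundness]\label{lem:soundness}
In the NO case, every set $I\subseteq\X^t$ with $\mu^t(I)\ge\delta$
contains a hyperedge of $\Hy_0$.
\end{lemma}

\begin{proof}
Choose independent random flat lines $\lambda_1,\dots,\lambda_t$. For
$z\in\F_3^t$, let
$$\Lambda(z)=(\lambda_1(z_1),\dots,\lambda_t(z_t))\in\X^t,$$
and let $J=\{z:\Lambda(z)\in I\}$. If $z$ is uniform, then $\Lambda(z)$
has distribution $\mu^t$. Hence the density $\rho$ of $J$ in $\F_3^t$
satisfies $\E\rho\ge\delta$.

Apply Lemma~\ref{lem:coupling} to the random triangle $(z,z,z)$. It shows
that $J^3$ contains at least a $\varphi(\rho)$ fraction of the triangles
in $\F_3^t$. By convexity, $\E\varphi(\rho)\ge\varphi(\delta)=2\epsilon$.
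The constant triangles form a $3^{-t}\le\epsilon$ fraction of all
triangles. Therefore some nonconstant triangle $(z^0,z^1,z^2)$ satisfies
\begin{equation}\label{eq:triangle}
\Pr_{\lambda_1,\dots,\lambda_t}
\big[\Lambda(z^0),\Lambda(z^1),\Lambda(z^2)\in I\big]\ge\epsilon .
\end{equation}
In each position $i$, the entries $z^0_i,z^1_i,z^2_i$ are all equal or all
distinct. Pick a position $j$ where they are distinct, and reorder the
triangle so that $z^b_j=b$ for each $b\in\F_3$. By averaging, fix the
lines $\lambda_i$ with $i\ne j$ so that \eqref{eq:triangle} holds over the
choice of $\lambda_j$ alone.

For a point $x$ with role $b$, let $a(x)$ be the vertex that has $x$ in
position $j$ and $\lambda_i(z^b_i)$ in every position $i\ne j$. Let
$K=\{x\in\X:a(x)\in I\}$. Since $a(\lambda_j(b))=\Lambda(z^b)$, the set
$K$ contains a random flat line with probability at least $\epsilon$. By
Lemma~\ref{lem:key}, it contains a noisy line $\lambda$.

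The vertices $a(\lambda(0))$, $a(\lambda(1))$ and $a(\lambda(2))$ lie in
$I$. In position $j$ they form the noisy line $\lambda$. In any other
position $i$ they are equal or form the flat line $\lambda_i$. So they are
a hyperedge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to remove the weights and bound the size. Given its role and
type, the polynomial of a point drawn from $\mu$ is uniform. So every
value of $\mu$ is an integer multiple of $1/M$, where
$$M=3\cdot|E|^k\binom{k}{k/2}\cdot3^{k^2R^2}.$$
Obtain $\Hy$ by replacing each vertex $a$ of $\Hy_0$ with $M^t\mu^t(a)$
copies, and each hyperedge with all triples consisting of one copy of each
of its vertices. Then $\Hy$ has $N=M^t$ vertices.

A proper coloring of $\Hy_0$ gives one of $\Hy$. Conversely, take an
independent set of $\Hy$ with at least $\delta N$ vertices. The vertices
of $\Hy_0$ that have a copy in it form an independent set of weight at
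least $\delta$. The two items of the theorem therefore follow from
Lemmas~\ref{lem:completeness} and~\ref{lem:soundness}.

Since $\log(1/\epsilon)=O(s)$, we have $t,k=O(s)$ and $\ell=O(\log s)$.
Thus $R=s^{O(1)}$ and $|E|\le n^{O(\log s)}$, and
$$\log N=t\log M=O(s^2\log s\cdot\log n)+s^{O(1)}.$$
The flat and noisy lines can be listed in time $\poly(n,M)$ by enumerating
$\theta$, $h$, $f$ and $p$. So $\Hy$ can be constructed in time
$\poly(n,N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A 3-colorable hypergraph is $q$-colorable, so we may take $q=3$. Suppose
first that $\kappa=3$.

For the first item, let $s=\lceil\log n\rceil$. There is a constant $C_0$
such that $\log N\le s^{C_0}$ for large $n$. So the reduction runs in
quasi-polynomial time, and $2^{-s}\le2^{-(\log N)^c}$ for $c=1/C_0$.

For the second item, let $s=\lceil2C\log\log n\rceil$. Then
$N\le n^{o((\log\log n)^3)}$. For large $n$ we have $\log N\le(\log n)^2$,
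and so $2^s\ge(\log N)^C$. A coloring with at most $2^s$ colors has a
color class of size at least $2^{-s}N$.

In both cases, the output of the assumed algorithm gives an independent
set of size at least $2^{-s}N$ if and only if the formula is satisfiable,
and this can be checked in polynomial time.

For $\kappa>3$, take as hyperedges all sets of $\kappa$ vertices that
contain a hyperedge of $\Hy$. Proper colorings of $\Hy$ remain proper. An
independent set of the new hypergraph with at least $\kappa$ vertices is
independent in $\Hy$. Since $N\ge3^t\ge1/\epsilon\ge2^{14s}$, we have
$2^{-s}N\ge\kappa$ for large $n$, and the same argument applies.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $\eta=\varphi(\epsilon)$, and set
\begin{equation}\label{eq:params}
r=\left\lceil\log\frac{16}{\eta^2}\right\rceil,\qquad
k=2\left\lceil\frac{2r\log R_0}{\gamma}\right\rceil,\qquad
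\ell=\left\lceil\frac{4\log(2r)}{\gamma}\right\rceil .
\end{equation}
Then $r\le k=O(\log1/\epsilon)$ and $\ell=O(\log\log1/\epsilon)$.

Suppose that $K$ contains a random flat line with probability at least
$\epsilon$, but contains no noisy line. We will construct a labeling that
contradicts the NO case. For each type $\tau$, define subsets of $Q_\tau$
by
$$A_\tau=\{f:(0,\tau,f)\in K\},\quad B_\tau=\{f:(1,\tau,f)\in K\},\quad
C_\tau=\{f:(2,\tau,f)\in K\}.$$
For a query $\theta$ and a constant $b\in\F_3$, let
$$T_b(\theta)=\E_{h\in Q_\bu,\ f\in Q_\bv,\ p\in L_\bu}
\Big[A_\bu(h)\,B_\bv(f)\,C_\bv\big(-f-(h+p^2+b)\circ\pi\big)\Big].$$
Since $K$ contains no noisy line, $T_1(\theta)=0$ for every $\theta$. We
first show that $T_0$ is large on average.

\begin{claim}\label{claim:positive}
$\E_\theta T_0(\theta)\ge\eta$.
\end{claim}

\begin{proof}
For a query $\theta$ and $w\in Q_\bv$, define three subsets of $Q_\bu$:
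$$X=A_\bu,\qquad Y=\{y:w+y\circ\pi\in B_\bv\},\qquad
Z=\{z:-w+z\circ\pi\in C_\bv\}.$$
For $\nu\in Q_\bu$, let
$$D_{\theta,w}(\nu)=\Pr_{x,y\in Q_\bu}
[\,x\in X,\ y\in Y,\ -x-y-\nu\in Z\,].$$
Fix $\theta$ and $\nu$, and choose $w,x,y$ at random. Then $h=x$ and
$f=w+y\circ\pi$ are independent and uniform in $Q_\bu$ and $Q_\bv$. Also
$$-w+(-x-y-\nu)\circ\pi=-f-(h+\nu)\circ\pi .$$
It follows that
$$\E_wD_{\theta,w}(\nu)=\E_{h,f}
\Big[A_\bu(h)\,B_\bv(f)\,C_\bv\big(-f-(h+\nu)\circ\pi\big)\Big].$$
With $\nu=0$, the hypothesis on $K$ reads
$\E_{\theta,w}D_{\theta,w}(0)\ge\epsilon$. With $\nu=p^2$, we get
$T_0(\theta)=\E_{w,p}D_{\theta,w}(p^2)$. Theorem~\ref{thm:squares},
applied to $L_\bu$ and $Q_\bu$, gives
$\E_pD_{\theta,w}(p^2)\ge\varphi(D_{\theta,w}(0))$. By convexity,
$$\E_\theta T_0(\theta)\ge\E_{\theta,w}\varphi(D_{\theta,w}(0))
\ge\varphi(\epsilon)=\eta .\qedhere$$
\end{proof}

Let $\alpha$ be a linear functional on $Q_\bv$. Call a coordinate
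$i\in[k]$ \emph{heavy} for $\alpha$ if $|\supp\alpha_i|>r$. Call $\alpha$
\emph{good} if $\alpha(1)\ne0$ and $\alpha$ has at most $r$ heavy
coordinates.

\begin{claim}\label{claim:good}
$\displaystyle\E_\theta\sum_{\alpha\text{ good}}
|\widehat A_\bu(\pi\alpha)|^2\,|\widehat B_\bv(\alpha)|^2\ge\eta^2/8$.
\end{claim}

\begin{proof}
Expand $A_\bu$, $B_\bv$ and $C_\bv$ in characters. Averaging over $f$
forces $B_\bv$ and $C_\bv$ to contribute the same functional $\alpha$.
Averaging over $h$ then forces $A_\bu$ to contribute $\pi\alpha$. Thus
$$T_b(\theta)=\sum_\alpha\widehat A_\bu(\pi\alpha)\,
\widehat B_\bv(\alpha)\,\widehat C_\bv(\alpha)\;\omega^{-b\alpha(1)}\,
\E_{p\in L_\bu}\overline{\chi_{\pi\alpha}(p^2)} .$$
The terms with $\alpha(1)=0$ cancel in $T_0(\theta)-T_1(\theta)$. By
Claim~\ref{claim:positive} and the first item of Lemma~\ref{lem:gauss},
$$\eta\le2\,\E_\theta\sum_{\alpha(1)\ne0}|\widehat A_\bu(\pi\alpha)|\,
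|\widehat B_\bv(\alpha)|\,|\widehat C_\bv(\alpha)|\;
3^{-\rank(\pi\alpha)/2}.$$
Applying Cauchy--Schwarz over $(\theta,\alpha)$, and \eqref{eq:parseval}
to $C_\bv$, gives
\begin{equation}\label{eq:cs}
\frac{\eta^2}{4}\le\E_\theta\sum_{\alpha(1)\ne0}
|\widehat A_\bu(\pi\alpha)|^2\,|\widehat B_\bv(\alpha)|^2\;
3^{-\rank(\pi\alpha)} .
\end{equation}

Now fix $e_1,\dots,e_k$, and hence $\bv$, and let $\alpha$ have more than
$r$ heavy coordinates. A random set $S$ of size $k/2$ misses all of them
with probability at most $2^{-r}$. If $S$ contains a heavy coordinate $i$,
then $(\pi\alpha)_i=\alpha_i$, and so $\rank(\pi\alpha)>r$ by the second
item of Lemma~\ref{lem:gauss}. Therefore
$$\E_S3^{-\rank(\pi\alpha)}\le2^{-r}+3^{-r}\le2^{1-r}\le\eta^2/8 .$$
We have $|\widehat A_\bu(\pi\alpha)|\le1$, and the set $B_\bv$ does not
depend on $S$. By \eqref{eq:parseval}, the functionals with more than $r$
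heavy coordinates contribute at most $\eta^2/8$ to the right side of
\eqref{eq:cs}. The remaining terms are those with $\alpha$ good, and in
them we bound $3^{-\rank(\pi\alpha)}$ by $1$.
\end{proof}

We now define two random labels $x^\tau,y^\tau\in\Omega_\tau$ for every
type $\tau$. All the choices below are independent.
\begin{itemize}
\item Pick $\alpha$ with probability $|\widehat B_\tau(\alpha)|^2$. For
each $i$, pick $x^\tau_i$ uniformly from $\supp\alpha_i$.
\item Pick $\beta$ with probability $|\widehat A_\tau(\beta)|^2$. For each
$i$, pick $y^\tau_i$ uniformly from $\supp\beta_i$.
\end{itemize}
By \eqref{eq:parseval}, these probabilities sum to at most one. If no
functional is picked, or if a support is empty, we use arbitrary labels.

Choose a random query $\theta$. By Claim~\ref{claim:good}, with
probability at least $\eta^2/8$ the functional $\alpha$ picked for $\bv$
is good and the functional $\beta$ picked for $\bu$ equals $\pi\alpha$.
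Fix such $\theta$, $\alpha$ and $\beta$, and let $i\notin S$. By
\eqref{eq:marginals}, the values of $\beta_i$ sum to $\alpha(1)\ne0$. So
$\supp\beta_i$ is nonempty and $\beta_i(y^\bu_i)\ne0$. Again by
\eqref{eq:marginals}, some element of $\supp\alpha_i$ is mapped to
$y^\bu_i$ by $\pi_{e_i}$. Hence $\pi_{e_i}(x^\bv_i)=y^\bu_i$ with
probability at least $1/r$ if $i$ is not heavy, and at least $1/R$ if it
is. These events are independent for different $i$, and at most $r$
coordinates are heavy. Altogether,
\begin{equation}\label{eq:success}
\Pr\big[\pi_{e_i}(x^\bv_i)=y^\bu_i\text{ for all }i\notin S\big]
\ge\frac{\eta^2}{8}\,r^{-k}R^{-r}.
\end{equation}

By averaging, fix all the labels $x^\tau,y^\tau$, the set $S$ and the
edges $e_i$ with $i\in S$ so that \eqref{eq:success} still holds. The
other $k/2$ edges remain independent and uniform. Now $x^\bv$ is a
function of $(v_i)_{i\notin S}$, and $y^\bu$ is a function of
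$(u_i)_{i\notin S}$. Their coordinates outside $S$ therefore form a
labeling of $G^{k/2}=G_0^{\ell k/2}$. By Theorem~\ref{thm:raz},
\begin{equation}\label{eq:contradiction}
\frac{\eta^2}{8}\,r^{-k}R^{-r}\le2^{-\gamma\ell k/2}.
\end{equation}
On the other hand, the choices in \eqref{eq:params} give
$$R^r=2^{\ell r\log R_0}\le2^{\gamma\ell k/4}
\qquad\text{and}\qquad
\frac{8}{\eta^2}\,r^k\le2^{r-1}r^k<(2r)^k\le2^{\gamma\ell k/4}.$$
The product of these two bounds contradicts \eqref{eq:contradiction}. So
$K$ contains a noisy line. \qed

\end{document}
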